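\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\def\Z{\mathbb Z}
\def\m{\mathfrak m}
\def\mfK{\mathfrak K}
\def\Pbar{\overline{P}}
\def\DG{\operatorname{DG}}
\def\DGG{\operatorname{DG}\Gamma}
\def\Tor{\operatorname{Tor}}
\def\Ext{\operatorname{Ext}}
\def\SL{\operatorname{SL}}
\def\wt{\operatorname{wt}}
\def\pd{\operatorname{pd}}
\def\e{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{data}[theorem]{Data}
\newtheorem{facts}[theorem]{Facts}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{chunk}[theorem]{}
\numberwithin{equation}{theorem}

\begin{document}

\title[The minimal resolution of a licci ideal]{The minimal resolution of a licci ideal is a $\DG$-algebra}
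\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a commutative Noetherian local ring and $I$ be an ideal of $P$ in the linkage class of a complete intersection. We prove that the minimal free resolution of $P/I$ is an associative, graded-commutative Differential Graded algebra with divided powers. The grade of $I$, the number of links, and the characteristic are arbitrary. The resolution is a specialization of a graded resolution whose $i$th module is generated in degrees greater than $(i-1)\delta$ and at most $i\delta$, for some $\delta$; such a resolution has only one homogeneous multiplication. As a consequence, $P/I$ is resolved over any hypersurface ring $P/(f)$, with $f\in I$, by means of a single homotopy.
\end{abstract}

\maketitle

\section{Introduction.}

Let $P$ be a commutative Noetherian local ring, $I$ be an ideal of $P$, and $F$ be the minimal free resolution of $P/I$. If $F$ is a Differential Graded algebra, then the homological algebra of $P/I$ is much easier to handle. For example, each $f\in I$ has the matrix factorization $d+e$, where $d$ is the differential and $e\in F_1$ satisfies $d(e)=f$. Kustin \cite{Ku19} studies the ideal $(\mfK,f)$, where $\mfK$ is generated by a regular sequence of length four and $\mfK:f$ is Gorenstein. He carries the multiplication on the resolution of $P/(\mfK:f)$ across one link, with the help of an additional homotopy, and obtains a matrix factorization of $f$. We ask whether a multiplication which starts at a complete intersection survives any number of links, in any grade.

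Buchsbaum and Eisenbud \cite{BE77} conjectured that $F$ is always a $\DG$-algebra, and proved this when $F$ has length at most three. The conjecture fails for some perfect ideals of grade four \cite{Av81} and some Gorenstein ideals of grade five \cite{Sr96}. In grade four, it holds for Gorenstein ideals \cite{KM80,Ku87} and, if two is a unit, for perfect almost complete intersections \cite{Pa93,Ku94}. It also holds for several families of ideals in the linkage class of a complete intersection, or \emph{licci} ideals: those which are one link from a complete intersection \cite{AKM}, Herzog ideals \cite{KM83}, the Huneke--Ulrich ideals (see \cite{Sr91}), and Koszul licci ideals \cite{GMMP}. For each family the products were constructed from an explicit description of the resolution. As far as we know, the case of an arbitrary licci ideal was open in every grade larger than three.

We prove the conjecture of Buchsbaum and Eisenbud for all licci ideals in all Noetherian local rings. This is Theorem~\ref{main}.

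No product is written down. We call a graded resolution \emph{narrow} if, for some $\delta$, its $i$th module is generated in degrees $g$ with
$$(i-1)\delta<g\le i\delta.$$
It is a familiar fact that a grading can force comparison maps to be unique. This happens for a narrow resolution, and associativity follows at once; see Section~\ref{s-narrow}. The real work is in Theorem~\ref{model}, which states that the minimal resolution of every licci ideal is a specialization of a narrow resolution. Its proof occupies Sections~\ref{s-KM} through \ref{s-proof}.

The graded ideals that we use come from the Kac--Moody algebra of a T-shaped graph. They are due to Guerrieri, Ni, and Weyman, who prove that these ideals are the generic licci ideals in grade three and characteristic zero \cite{GNW1} and conjecture the same in every grade \cite{GNW2}. We need only a specialization statement, and we prove it, over any local ring, in Sections~\ref{s-link} and \ref{s-spec}. The bounds on the degrees are obtained in Section~\ref{s-deg}. They come from standard monomial theory, by the argument which shows that the coordinate rings of Schubert varieties are Koszul \cite{LLM,Pr70}. The lower bound, at the last step of the resolution, is related to the numerical condition for licci ideals found by Huneke and Ulrich \cite{HU87}.

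Section~\ref{s-app} returns to matrix factorizations.

\tableofcontents

\section{Terminology and elementary facts about linkage.}

\begin{chunk}
A sequence $y=y_1,\dots,y_c$ in a commutative Noetherian ring $A$ is \emph{weakly regular} if each $y_j$ is a non-zerodivisor on $A/(y_1,\dots,y_{j-1})$. We allow this quotient to be zero. An equivalent condition is that the Koszul complex on each initial segment of $y$ is acyclic. The ideals $I$ and $J$ are \emph{linked by $y$} if $I=(y):J$ and $J=(y):I$.

An ideal $I$ of a local ring is \emph{licci} if there are proper ideals $I_0,\dots,I_n=I$ such that $I_0$ is generated by a regular sequence and each $I_j$ is linked to $I_{j+1}$ by a regular sequence. The length of each of these sequences is the grade of $I$.
\end{chunk}

\begin{chunk}
A \emph{$\DG$-algebra} over $A$ is a complex $(F,d)$ of free $A$-modules, with $F_0=A$, which has a unitary, associative, graded-commutative product, such that $d$ obeys the Leibniz rule and $x^2=0$ for $x$ in odd position. It is a \emph{$\DGG$-algebra} if, in addition, the elements in positive even position have divided powers $x^{(n)}$ with $d(x^{(n)})=d(x)x^{(n-1)}$. We use ``position'' for homological degree and ``degree'' for an internal grading.
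\end{chunk}

The next lemma goes back to Peskine and Szpiro \cite{PS74}. We include the proof because our rings are not assumed to be Gorenstein.

\begin{lemma}\label{link}
Let $y$ be a weakly regular sequence of length $c\ge1$ in an ideal $I$ of a Noetherian ring $A$, and let $J=(y):I$. Suppose that $G$ is a resolution of $A/I$ by finitely generated projective modules, of length at most $c$, with $G_0=A$.
\begin{enumerate}[\rm(a)]
\item\label{link.a} The dual complex $G^*$ resolves $J/(y)$, and $\pd_AA/J\le c$.
\item\label{link.b} If $A\to A'$ is a map of Noetherian rings and $y$ is weakly regular in $A'$, then $G\otimes_AA'$ resolves $A'/IA'$ and $JA'=yA':IA'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be the Koszul complex on $y$ and $K\to G$ be a comparison map which is the identity in position zero. The complex $G^*$ resolves $\Ext^c_A(A/I,A)$, because the lower $\Ext$ modules vanish. The map $\Ext^c_A(A/I,A)\to\Ext^c_A(A/(y),A)$ is the inclusion of $J/(y)$ into $A/(y)$. In particular,
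\begin{equation}\label{image}
J=(y)+\operatorname{im}(G_c^*\to K_c^*=A).
\end{equation}
The mapping cone of $G^*\to K^*$ resolves $A/J$. It has length $c+1$ and its last map splits. This proves (\ref{link.a}).

Suppose that $G\otimes A'$ is not acyclic, and localize at a prime which is minimal in the support of its higher homology. This prime contains $IA'$, so the localization has depth at least $c$. That contradicts the acyclicity lemma. Thus $G\otimes A'$ is a resolution, and (\ref{image}), applied over both $A$ and $A'$, gives the rest of (\ref{link.b}).
\end{proof}

\begin{chunk}\label{elem}
Let $P$ be local, and let two vectors in $P^n$ have entries which generate the same ideal $I$. Assume that $I$ needs fewer than $n$ generators. Then one vector is carried to the other by a product of elementary matrices, each of which adds a multiple of one entry to an adjacent entry. Indeed, each surjection $P^n\to I$ is the direct sum of a minimal free cover and a zero map on a non-zero free module. So the two vectors differ by an element of $\SL_n(P)$, and this group is generated by the indicated matrices.
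\end{chunk}

\section{The main results.}

\begin{data}\label{data}
Let $(P,\m,k)$ be a commutative Noetherian local ring, $I$ be a licci ideal of $P$ of grade $c$, and $\Lambda$ be the localization of $\Z$ at the kernel of $\Z\to k$.
\end{data}

\begin{theorem}\label{main}
Adopt Data~{\rm\ref{data}}. The minimal resolution of $P/I$ by free $P$-modules is a $\DGG$-algebra.
\end{theorem}

If $c\le 1$, then $I$ is generated by a regular sequence and the resolution is a Koszul complex. For $c\ge2$, Theorem~\ref{main} is the combination of Proposition~\ref{narrowDG} and Theorem~\ref{model} below.

\begin{definition}
Let $A$ be a non-negatively graded ring and $\delta$ be a positive integer. A graded free resolution $F$ over $A$, with $F_0=A$, is \emph{$\delta$-narrow} if each $F_i$ has a homogeneous basis whose degrees $g$ satisfy $(i-1)\delta<g\le i\delta$.
\end{definition}

\begin{proposition}\label{narrowDG}
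Let $F$ be a $\delta$-narrow resolution over a ring $A$ which is torsion-free as an abelian group. Then $F\otimes_AP$ is a $\DGG$-algebra for every commutative $A$-algebra $P$.
\end{proposition}

\begin{theorem}\label{model}
Adopt Data~{\rm\ref{data}}, with $c\ge2$. There are a polynomial ring $A=\Lambda[t_1,\dots,t_\ell]$ whose variables have non-negative degrees, a positive integer $\delta$, a $\delta$-narrow resolution $F$ over $A$, and a ring homomorphism $A\to P$, such that $F\otimes_AP$ is the minimal free resolution of $P/I$.
\end{theorem}

\begin{examples}
The narrow grading is visible in the classical families. The maximal order Pfaffians of a generic alternating matrix of size $2\delta+1$ have a resolution generated in degrees $0$, $\delta$, $\delta+1$, and $2\delta+1$. For the ideal generated by the entries of $Yx$ and by $\det Y$, where $Y$ is a generic $c\times c$ matrix and $x$ is a generic column, give the entries of $Y$ degree $1$ and the entries of $x$ degree $c-1$. Then $\delta=c$ and, for $1\le i\le c$, the generators of $F_i$ have degree $ic$ or $ic-(i-1)$.
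\end{examples}

\section{A narrow resolution is a $\DGG$-algebra.}\label{s-narrow}

\begin{proof}[Proof of Proposition~{\rm\ref{narrowDG}}]
The module $F_{i+1}$ is zero in all degrees up to $i\delta$, and $F$ is acyclic. Hence, for $i\ge1$,
\begin{equation}\tag{$*$}
\text{a cycle in $F_i$ of degree at most $i\delta$ is zero.}
\end{equation}
The module in position $i$ of $F^{\otimes n}$ is generated in degrees at most $i\delta$. By ($*$) and induction on $i$, two degree-preserving maps of complexes $F^{\otimes n}\to F$ which agree in position zero are equal.

The comparison theorem extends $A\otimes_AA\to A$ to a degree-preserving map of complexes $F\otimes_AF\to F$. Take this map as the product. The uniqueness statement, for $n=1$, $2$, and $3$, shows that the product is unitary, graded-commutative, and associative. If $x$ is a basis element in odd position, then $x^2$ is a cycle, and so $x^2=0$ by ($*$). Graded-commutativity now shows that every element in odd position squares to zero.

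View $F$ inside $F\otimes_\Z\mathbb Q$, where $x^{(n)}=x^n/n!$ defines divided powers. Let $x$ be a basis element of $F_i$, with $i$ even and positive, and assume by induction that $x^{(n-1)}\in F$. Then $d(x)x^{(n-1)}$ is a cycle of $F$ in positive position. It equals $d(z)$ for some $z\in F_{ni}$ of degree at most $ni\delta$. Apply ($*$) to $n!z-x^n$ to see that $x^{(n)}=z\in F$.

Write $P=A'/\mathfrak a$, where $A'$ is a polynomial ring over $A$ on some set of variables. The formulas
$$(rx)^{(n)}=r^nx^{(n)}\quad\text{and}\quad (x+x')^{(n)}=\sum_j x^{(j)}x'^{(n-j)}$$
show that the torsion-free algebra $F\otimes_AA'$ is closed under divided powers. They also show that the class of $x^{(n)}$ modulo $\mathfrak a$ depends only on the class of $x$. Thus $F\otimes_AP$ is a $\DGG$-algebra.
\end{proof}

\section{Preliminaries about a Kac--Moody module.}\label{s-KM}

\begin{data}\label{KM}
Fix integers $c\ge2$ and $N\ge1$. Consider the T-shaped graph which is the union of the two paths
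$$1,\,2,\,\dots,\,c-1,\,a_1,\,\dots,\,a_N\qquad\text{and}\qquad 1,\,2,\,\dots,\,c-1,\,b_1,\,\dots,\,b_N.$$
Write $a=a_1$ and $b=b_1$. The Kac--Moody algebra of this graph has simple roots $\alpha_i$, Chevalley generators $e_i$ and $f_i$, simple reflections $s_i$, and Weyl group $W$. Let $\lambda$ be the fundamental weight of the vertex $1$. Let $V(n\lambda)$ be the $\Z$-form of the integrable module of highest weight $n\lambda$ which is generated from the highest weight vector $v_{n\lambda}$ by the divided powers $f_i^{(r)}$. Put $V=V(\lambda)$.

If $\nu$ is a weight of $V$, then $|\nu|_i\ge0$ denotes the coefficient of $\alpha_i$ in $\lambda-\nu$. We write $\nu'\le\nu$ if $\nu-\nu'$ is a sum of simple roots. For $\mu\in W\lambda$, the weight space $V_\mu$ has rank one; let $v_\mu$ be a generator. If, moreover, $\langle\mu,\alpha_i^\vee\rangle\ge0$, then $\mu+\alpha_i$ is not a weight.

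Let $P$ be a commutative ring. Each vertex $i$ gives a copy $G_i$ of $\SL_2(P)$, which acts on $V_P=V\otimes P$ and on $\widehat V_P=\prod_\nu V_\nu\otimes P$. We use the elements
$$x_i(r)=\begin{bmatrix}1&r\\0&1\end{bmatrix},\quad
x_{-i}(r)=\begin{bmatrix}1&0\\r&1\end{bmatrix},\quad\text{and}\quad
\dot s_i=\begin{bmatrix}0&-1\\1&0\end{bmatrix}$$
of $G_i$. Let $\mathcal O(P)\subseteq V_P$ be the orbit of $v_\lambda$ under the group generated by the $G_i$.
\end{data}

\begin{definition}\label{ideals}
For $1\le j\le c$ and $0\le h,l\le N$, let
\begin{align*}
\e_j&=\lambda-\alpha_1-\dots-\alpha_{j-1}\quad\text{and}\\
\e_{hl}&=\e_c-(\alpha_{a_1}+\dots+\alpha_{a_h})-(\alpha_{b_1}+\dots+\alpha_{b_l}).
\end{align*}
These weights lie in $W\lambda$. Their weight spaces are generated by the vectors obtained by applying the corresponding $f_i$ to $v_\lambda$, in the order listed. For $v\in\widehat V_P$, let $y_j(v)$ and $m_{hl}(v)$ be the coordinates of $v$ on these vectors. Thus $m_{00}=y_c$. Define the sequence $y(v)=y_1(v),\dots,y_c(v)$ and the ideals
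$$I(v)=\big(y(v),m_{10}(v),\dots,m_{N0}(v)\big)\quad\text{and}\quad
J(v)=\big(y(v),m_{01}(v),\dots,m_{0N}(v)\big).$$
\end{definition}

\begin{chunk}\label{levi}
The weight spaces with $|\nu|_b=0$ form the standard representation of the group $\SL_{c+N}$ attached to the first path, and the listed generators of $I(v)$ are the coordinates of $v$ in this representation. If $i\neq b$, then $G_i$ preserves the grading by $|\nu|_b$; hence it does not change the ideal $I(v)$. If $i$ is on the first path, then $x_{\pm i}(r)$ act on the generators of $I(v)$ by the elementary matrices of \ref{elem}. The symmetry of the graph exchanges $a$ with $b$ and $I$ with $J$, so the corresponding statements hold for $J(v)$. If $i\notin\{a,b\}$, then $G_i$ does not change the ideal $(y(v))$.
\end{chunk}

\begin{chunk}\label{cell}
A \emph{route} to $\mu\in W\lambda$ is a sequence of vertices $i_1,\dots,i_\ell$ with
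$$\lambda>s_{i_1}\lambda>s_{i_2}s_{i_1}\lambda>\dots>s_{i_\ell}\cdots s_{i_1}\lambda=\mu.$$
Every $\mu\in W\lambda$ has a route. A route is a reduced word, so the roots $\beta_j=s_{i_\ell}\cdots s_{i_{j+1}}\alpha_{i_j}$ are positive and distinct. Define
$$v(t)=x_{i_\ell}(t_\ell)\dot s_{i_\ell}\cdots x_{i_1}(t_1)\dot s_{i_1}v_\lambda\in\mathcal O(\Z[t_1,\dots,t_\ell]).$$
Give $t_j$ the \emph{multidegree} $\beta_j$. By induction on $\ell$, the coordinates of $v(t)$ of weight $\nu$ are homogeneous of multidegree $\nu-\mu$. Also, $v(0)=\pm v_\mu$.
\end{chunk}

We use the following consequences of the theory of canonical bases.

\begin{facts}\label{CB}
Let $B$ be the canonical basis of $V$. The canonical basis of $V(n\lambda)$ has the form $\{C(w)\}$, where $w$ runs over a set of words $\pi_1\cdots\pi_n$ in the alphabet $B$. Call these words \emph{standard}.
\begin{enumerate}[\rm(a)]
\item\label{CB.a} The module map $V(n\lambda)\to V^{\otimes n}$, with $v_{n\lambda}\mapsto v_\lambda^{\otimes n}$, sends $C(\pi_1\cdots\pi_n)$ to $\pi_1\otimes\dots\otimes\pi_n$ plus an integer combination of other tensors $\rho_1\otimes\dots\otimes\rho_n$ of the same weight. In each of these, $\wt\rho_j<\wt\pi_j$ at the first index $j$ with $\rho_j\neq\pi_j$.
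\item\label{CB.b} A word is standard if and only if each pair of consecutive letters is standard.
\item\label{CB.c} Fix a route to $\mu$. There is a finite set $B_\mu\subseteq B$ such that, for every $n$, the Demazure module
$$D_\mu(n)=\sum_{r_1,\dots,r_\ell}\Z f_{i_\ell}^{(r_\ell)}\cdots f_{i_1}^{(r_1)}v_{n\lambda}$$
has the basis $\{C(w)\mid w\text{ is a standard word with all letters in }B_\mu\}$. This module is stable under every $e_i^{(r)}$.
\end{enumerate}

Assertion (\ref{CB.a}) is \cite[Thm.~2.7 and Prop.~2.11]{BW16}, applied repeatedly to $V(n\lambda)\to V\otimes V((n-1)\lambda)$, with $q=1$. The standard words form the crystal of $V(n\lambda)$ inside $B^{\otimes n}$. This crystal is realized by Lakshmibai--Seshadri paths \cite{Li94,Ka96}. A path of shape $n\lambda$ is the same as a concatenation of $n$ paths of shape $\lambda$ in which the last direction of each is at least the first direction of the next, in the Bruhat order; see \cite{Li98}. This gives (\ref{CB.b}).

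By \cite[Prop.~3.2.3]{Ka93} and \cite[Sect.~5]{Li94}, the Demazure module is spanned over $\mathbb Q$ by the basis elements of the Demazure crystal, and this crystal consists of the paths whose directions are all at most $s_{i_\ell}\cdots s_{i_1}$. To get (\ref{CB.c}) over $\Z$, let $i=i_\ell$, let $w$ be in the Demazure crystal, and let $r=\varepsilon_i(w)$. Then $\tilde e_i^{\,r}w$ is in the Demazure crystal of the shorter route, and $f_i^{(r)}C(\tilde e_i^{\,r}w)$ is $C(w)$ plus an integer combination of elements $C(w')$ with $\varepsilon_i(w')>r$. Use induction on $\ell$ and descending induction on $r$.
\end{facts}

Let $p_\pi$, for $\pi\in B$, be the coordinate functions on $V$. If $v\in\mathcal O(P)$, then $v^{\otimes n}$ is in the image of $V(n\lambda)\otimes P$.

\begin{observation}\label{straight}
If the word $\rho\rho'$ is not standard, then there is an identity
$$p_\rho p_{\rho'}=\sum n_{\pi\pi'}\,p_\pi p_{\pi'},\qquad n_{\pi\pi'}\in\Z,$$
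which holds on $\mathcal O(P)$ for all $P$. Each word $\pi\pi'$ in the sum has the same weight as $\rho\rho'$ and satisfies $\wt\pi>\wt\rho$.
\end{observation}

\begin{proof}
View each product $p_\rho p_{\rho'}$ as a linear form on $V(2\lambda)$. By \ref{CB}.(\ref{CB.a}), it is a combination of the dual basis elements $C(\pi\pi')^*$ with $\wt\pi>\wt\rho$, plus $C(\rho\rho')^*$ in the case that $\rho\rho'$ is standard. In each weight, the equations for the standard words form a finite unitriangular system. Solve it for the $C(\pi\pi')^*$ and substitute.
\end{proof}

\begin{observation}\label{pluck}
On $\mathcal O(P)$, one has $m_{01}m_{h0}\equiv m_{00}m_{h1}$ modulo $(y_1,\dots,y_{c-1})$, for $0\le h\le N$.
\end{observation}

\begin{proof}
We may assume that $h\ge1$. The image of $V(2\lambda)$ consists of symmetric tensors. So, by \ref{CB}.(\ref{CB.a}), the two letters of a standard word have comparable weights. The weights $\e_{01}$ and $\e_{h0}$ are not comparable; hence Observation~\ref{straight} applies to $m_{01}m_{h0}$. The only weights above $\e_{01}$ are $\e_1,\dots,\e_c$. It follows that $m_{01}m_{h0}\equiv n\,m_{00}m_{h1}$ for a fixed integer $n$.

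The weight spaces of the $\e_{hl}$ form the tensor product of the standard representations of the two groups $\SL_{N+1}$ attached to $a_1,\dots,a_N$ and $b_1,\dots,b_N$. Thus $\mathcal O(\Z)$ contains a vector with $y_1=\dots=y_{c-1}=0$ and every $m_{hl}$ equal to $1$. Therefore $n=1$.
\end{proof}

\begin{observation}\label{coords}
Fix a route to $\mu$.
\begin{enumerate}[\rm(a)]
\item\label{coords.a} The coefficients of the polynomial $v(t)^{\otimes n}$ span the image of $D_\mu(n)$ in $V^{\otimes n}$. In particular, $p_\pi(v(t))=0$ for $\pi\notin B_\mu$.
\item\label{coords.b} The coordinates of $v(t)$ generate the ring $\Z[t_1,\dots,t_\ell]$.
\end{enumerate}
\end{observation}

\begin{proof}
Use induction on $\ell$, and let $i=i_\ell$. The span in (\ref{coords.a}) is the image of
$$\sum_re_i^{(r)}\dot s_iD_{s_i\mu}(n)=\dot s_i\sum_rf_i^{(r)}D_{s_i\mu}(n)=\dot s_iD_\mu(n).$$
This is $D_\mu(n)$, because $D_\mu(n)$ is stable under all $e_i^{(r)}$ and $f_i^{(r)}$.

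The only monomial of multidegree $\alpha_i$ is $t_\ell$, and its coefficient in $v(t)$ is $\pm e_iv_\mu\neq0$. By (\ref{coords.a}) and \ref{CB}.(\ref{CB.c}), this coefficient is, up to sign, an element of $B$. So $\pm t_\ell$ is a coordinate of $v(t)$. Now apply $\dot s_i^{-1}x_i(-t_\ell)$ to $v(t)$ and use the induction hypothesis to obtain (\ref{coords.b}).
\end{proof}

\section{The ideals $I(v(t))$ and $J(v(t))$ are linked.}\label{s-link}

\begin{proposition}\label{generic}
Fix a route, let $S$ be a Noetherian ring, and view $v=v(t)$ over $A=S[t_1,\dots,t_\ell]$. Then $y(v)$ is weakly regular, $I(v)$ and $J(v)$ are linked by $y(v)$, and both $A/I(v)$ and $A/J(v)$ have projective dimension at most $c$.
\end{proposition}

\begin{proof}
If $\ell=0$, then $y_1=1$ and there is nothing to prove. Assume the result for $v$ over $A$. We prove it for $v'=x_i(t)\dot s_iv$ over $A'=A[t]$, where $t$ is one new variable. Write $y$, $I$, $J$ for the data of $v$, extended to $A'$, and $y'$, $I'$, $J'$ for the data of $v'$. By symmetry, we may assume that $i\neq a$. Then $J'=J$ by \ref{levi}. On a standard representation of $G_i$, the element $x_i(t)\dot s_i$ changes the coordinates $(\xi,\eta)$ to $(t\xi-\eta,\xi)$.

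If $i$ is $a_h$ or $b_h$, with $h\ge2$, then $y'=y$ and $I'=I$, and we are done.

If $1\le i\le c-1$, then $(y')=(y)$ and $I'=I$, and only weak regularity needs attention. We have $y_i'=ty_i-y_{i+1}$, $y'_{i+1}=y_i$, and $y_j'=y_j$ otherwise. The initial segments of $y'$ of length different from $i$ have the same Koszul complexes as those of $y$, up to isomorphism. The polynomial $y_i'$ is a non-zerodivisor on $(A/(y_1,\dots,y_{i-1}))[t]$, because its leading coefficient is a non-zerodivisor.

Finally, let $i=b$. Then $y_j'=y_j$ for $j<c$, and
$$m_{h0}'=tm_{h0}-m_{h1}\quad\text{for }0\le h\le N.$$
Work in $Q=A'/(y_1,\dots,y_{c-1})$, and put $g=m_{00}$ and $g'=m_{00}'$. The element $g$ is a non-zerodivisor of $Q$; hence so is $g'$, as above. Thus $y'$ is weakly regular. Observation~\ref{pluck} gives $gm'_{h0}=g'm_{h0}$, and therefore $gI'=g'I$ in $Q$. If an ideal $L$ of $Q$ contains a non-zerodivisor $z$, then $(z):L=zL^{-1}$, where the inverse is formed in the total ring of fractions. Since $g$ and $g'$ both belong to $J$, we obtain
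$$(g'):J=g'J^{-1}=(g'/g)I=I'\quad\text{and}\quad (g'):I'=g'(I')^{-1}=gI^{-1}=J.$$
So $I'$ and $J'=J$ are linked by $y'$. Lemma~\ref{link}.(\ref{link.a}) gives $\pd A'/I'\le c$.
\end{proof}

\section{Every licci ideal is a specialization of some $I(v(t))$.}\label{s-spec}

In this section $(P,\m)$ is a Noetherian local ring. It is important that the variables be sent into $\m$, because this is what makes the specialized resolution minimal. The tool is a form of the Birkhoff decomposition.

\begin{facts}\label{unip}
Let $U^+$ and $U^-$ be the groups of $P$-points of the positive and negative pro-unipotent Kac--Moody group schemes of Mathieu and Rousseau. They consist of the group-like elements in the completions of the positive and negative parts of the integral enveloping algebra, with coefficients in $P$. We need two properties; see \cite[Sect.~3]{Ro16} or \cite[Chap.~8]{Ma18}.
\begin{enumerate}[\rm(a)]
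\item\label{unip.a} The group $U^+$ acts on $V_P$ and the group $U^-$ acts on $\widehat V_P$. Each element acts as the identity plus terms which strictly raise, respectively lower, weights.
\item\label{unip.b} For each vertex $i$, there are semidirect products $U^\pm=x_{\pm i}(P)\ltimes U_i^\pm$ in which $U_i^+$ and $U_i^-$ are normalized by $G_i$.
\end{enumerate}
\end{facts}

For $\mu\in W\lambda$, let $Z_\mu=P^\times U^+v_\mu$, and let $Z_\mu^\circ$ be the set of elements of $Z_\mu$ which are congruent to a multiple of $v_\mu$ modulo $\m$.

\begin{lemma}\label{param}
For any route to $\mu$, the set $Z_\mu^\circ$ consists of the unit multiples of the vectors $v(\tau_1,\dots,\tau_\ell)$ with every $\tau_j\in\m$. In particular, if $s_i\mu<\mu$, then $Z^\circ_{s_i\mu}=x_i(\m)\dot s_iZ_\mu^\circ$.
\end{lemma}

\begin{proof}
If $s_i\mu<\mu$, then $x_i(P)$ fixes $v_\mu$. Hence $Z_\mu=P^\times U_i^+v_\mu$ and
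$$Z_{s_i\mu}=P^\times x_i(P)U_i^+\dot s_iv_\mu=x_i(P)\dot s_iZ_\mu.$$
By induction along the route, $Z_\mu$ consists of the unit multiples of the vectors $v(\tau)$, with $\tau_j\in P$. If every $\tau_j$ is in $\m$, then $v(\tau)\equiv\pm v_\mu$. Conversely, Observation~\ref{coords}.(\ref{coords.b}) and homogeneity show that each $t_j$ lies in the ideal generated by the coordinates of $v(t)$ of weight different from $\mu$. So $v(\tau)\in Z_\mu^\circ$ implies that every $\tau_j$ is in $\m$.
\end{proof}

\begin{lemma}\label{birk}
The orbit $\mathcal O(P)$ is contained in $X=\bigcup_{\mu\in W\lambda}U^-Z_\mu^\circ$.
\end{lemma}

\begin{proof}
The vector $v_\lambda$ is in $X$, so it is enough to show that each $G_i$ preserves $X$. By \ref{unip}.(\ref{unip.b}), $G_iU^-=U_i^-G_i$. Thus we need only show that $G_iZ_\mu^\circ\subseteq X$.

If $s_i\mu=\mu$, then $G_i$ fixes $v_\mu$ and normalizes $U_i^+$; so it preserves $Z^\circ_\mu$. If $s_i\mu>\mu$, then $Z_\mu^\circ\subseteq G_iZ^\circ_{s_i\mu}$ by Lemma~\ref{param}, and we may replace $\mu$ by $s_i\mu$.

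Assume that $s_i\mu<\mu$, and let $g\in G_i$. If the upper left entry of $g$ is a unit, then $g$ is a lower triangular matrix times $x_i(r)$, with $r\in P$. Otherwise, the upper right entry is a unit, and $g$ is a lower triangular matrix times $x_i(r)\dot s_i$, with $r\in\m$. In the first case, $x_i(r)$ belongs to $U^+$ and fixes $v_\mu$; so it preserves $Z_\mu^\circ$. In the second case, $x_i(r)\dot s_i$ carries $Z_\mu^\circ$ into $Z^\circ_{s_i\mu}$. The diagonal matrices of $G_i$ preserve every $Z_\nu^\circ$, by Lemma~\ref{param} and the homogeneity of $v(t)$, and $x_{-i}(P)\subseteq U^-$. Therefore $gZ_\mu^\circ\subseteq X$.
\end{proof}

\begin{lemma}\label{orbit}
Let $v\in\mathcal O(P)$, and assume that $y(v)$ is weakly regular.
\begin{enumerate}[\rm(a)]
\item\label{orbit.a} There are a route and elements $\tau_1,\dots,\tau_\ell$ of $\m$ such that $y(v(\tau))$ is weakly regular and the vectors $v$ and $v(\tau)$ have the same ideals $(y)$, $I$, and $J$.
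\item\label{orbit.b} The ideals $I(v)$ and $J(v)$ are linked by $y(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemmas~\ref{param} and \ref{birk}, $v$ is a unit multiple of $u\,v(\tau)$, with $u\in U^-$ and $\tau_j\in\m$. Each of the sets of weights
$$\{\e_1,\dots,\e_j\},\qquad\{\nu: |\nu|_b=0\},\qquad\{\nu: |\nu|_a=0\}$$
is closed under passage to a larger weight of $V$. By \ref{unip}.(\ref{unip.a}), $u$ changes the coordinates indexed by such a set by a unitriangular matrix. This proves (\ref{orbit.a}). For (\ref{orbit.b}), apply Proposition~\ref{generic} and Lemma~\ref{link}.(\ref{link.b}) to the map $\Z[t]\to P$ with $t_j\mapsto\tau_j$.
\end{proof}

\begin{proposition}\label{spec}
Adopt Data~{\rm\ref{data}}, with $c\ge2$. If $N$ is large, then there are a route and elements $\tau_1,\dots,\tau_\ell$ of $\m$ such that $I=I(v(\tau))$ and $y(v(\tau))$ is a regular sequence.
\end{proposition}

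\begin{proof}
Let $I_0,\dots,I_n=I$ be a chain of links which starts at a complete intersection. Choose $N$ so that each $I_j$ can be generated by $N$ elements. By Lemma~\ref{orbit}.(\ref{orbit.a}), it suffices to find, for each $j$, a vector $v\in\mathcal O(P)$ with $I(v)=I_j$ and $y(v)$ regular.

Let the regular sequence $z_1,\dots,z_c$ generate $I_0$. By \ref{elem} and \ref{levi}, the orbit contains the vector with coordinates $(z_1,\dots,z_c,1,0,\dots,0)$ in the weights with $|\nu|_a=0$, and with all other coordinates zero. This vector works for $j=0$.

Suppose that $I(v)=I_j$ and that the sequence $z$ links $I_j$ to $I_{j+1}$. Extend $z$ to a list of $c+N$ generators of $I_j$. By \ref{elem} and \ref{levi}, we may move $v$ within the orbit so that $y(v)=z$ and $I(v)$ is unchanged. Then $J(v)=I_{j+1}$ by Lemma~\ref{orbit}.(\ref{orbit.b}). Apply the symmetry of the graph, which preserves the orbit and $y$ and exchanges $I$ with $J$.
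\end{proof}

\section{The resolution of $I(v(t))$ is narrow.}\label{s-deg}

\begin{data}\label{field}
Fix a field $k$ and a route to $\mu$. Let $A=k[t_1,\dots,t_\ell]$, and write $y$, $I$, and $J$ for $y(v(t))$, $I(v(t))$, and $J(v(t))$ over $A$. Let $s$ be a new variable, and let $R$ be the $k$-subalgebra of $A[s]$ generated by the elements
$$[\pi]=p_\pi(v(t))\,s,\quad\text{for }\pi\in B_\mu.$$
The ring $R$ is graded by the exponent of $s$ and by multidegree. The multidegree of $[\pi]$ is $\wt\pi-\mu$. A subset $Y$ of $B_\mu$ is an \emph{upper set} if $\pi\in Y$, $\rho\in B_\mu$, and $\wt\rho>\wt\pi$ imply $\rho\in Y$. Let $\langle Y\rangle$ be the ideal of $R$ generated by the $[\pi]$ with $\pi\in Y$.
\end{data}

\begin{lemma}\label{koszul}
Let $Y'\subseteq Y$ be upper sets, and let $M=\langle Y\rangle/\langle Y'\rangle$. Every multidegree of $\Tor_j^R(M,k)$ is the multidegree of a product $[\pi_0][\pi_1]\cdots[\pi_j]$, with $\pi_0\in Y\setminus Y'$ and $\pi_1,\dots,\pi_j\in B_\mu$.
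\end{lemma}

\begin{proof}
Put a total order on $B_\mu$ in which letters of larger weight come first and in which $Y'$ and $Y$ are initial segments. Order the words of each length lexicographically. A word represents the product of its letters in $R$.

By \ref{CB}.(\ref{CB.b}) and Observation~\ref{straight}, a non-standard word is a linear combination of earlier words. So the standard words in $B_\mu$ span $R$. They also are independent. Indeed, a linear relation among those of length $n$ is a linear form on $V^{\otimes n}\otimes k$ which kills $v(t)^{\otimes n}$. By Observation~\ref{coords}.(\ref{coords.a}) and \ref{CB}.(\ref{CB.c}), it kills $C(w)$ for each standard word $w$ in $B_\mu$. The values of the standard words on these vectors form a unitriangular matrix by \ref{CB}.(\ref{CB.a}); hence the relation is trivial.

Filter $R$ by the lexicographic order, which is compatible with concatenation. The associated graded algebra $\overline R$ is the free associative algebra on $B_\mu$ modulo the non-standard words of length two. The ideal $\langle Y\rangle$ is spanned by the words whose first letter is in $Y$, and in each length these words form an initial segment. The same holds for $Y'$. Hence the graded right $\overline R$-module associated to $M$ is
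$$\overline M=\bigoplus_{\pi\in Y\setminus Y'}\pi\overline R.$$
For each letter $\pi$ there is an exact sequence
$$0\to\bigoplus_{\rho:\ \pi\rho\text{ is not standard}}\rho\overline R\to\overline R\xrightarrow{\ \pi\cdot\ }\pi\overline R\to0.$$
Splice these sequences to obtain a free resolution of $\overline M$. Its $j$th module has a basis indexed by words $\pi_0\cdots\pi_j$ with $\pi_0\in Y\setminus Y'$.

The lexicographic order also filters the bar complex which computes $\Tor^R(M,k)$. This filtration is finite in each degree in $s$, and the associated graded complex is the bar complex of $\overline M$ over $\overline R$. Thus, in each multidegree, the dimension of $\Tor_j^R(M,k)$ is at most that of $\Tor_j^{\overline R}(\overline M,k)$.
\end{proof}

From now on, the \emph{degree} of a multihomogeneous element is the coefficient of $\alpha_b$ in its multidegree. Each $t_j$ has non-negative degree, because $\beta_j$ is a positive root.

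\begin{proposition}\label{bounds}
Adopt Data~{\rm\ref{field}}, and assume that $\delta=|\mu|_b$ is positive. The minimal multigraded free resolution of $A/I$ is $\delta$-narrow.
\end{proposition}

\begin{proof}
The degree of $[\pi]$ is $\delta-|\wt\pi|_b$. It is always at most $\delta$. The generators of $I$ have degree $\delta$, and $m_{01},\dots,m_{0N}$ have degree $\delta-1$.

The generator of $R$ of weight $\mu$ is $\pm s$. So $R[s^{-1}]=A[s,s^{-1}]$ by Observation~\ref{coords}.(\ref{coords.b}). Invert $s$ and take the part of degree zero in $s$. This exact functor preserves multidegrees and turns a graded free resolution over $R$ into a free resolution over $A$. Consequently, the conclusion of Lemma~\ref{koszul} holds for the $A$-module which corresponds to $M$.

Take $Y'$ to be empty and $Y$ to be the set of letters with $|\wt\pi|_b=0$. The corresponding $A$-module is $I$. It follows that
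\begin{equation}\label{upper}
\Tor_i^A(A/I,k)\text{ lives in degrees at most }i\delta.
\end{equation}
Next take $Y$ to be the set of letters with $|\wt\pi|_a=0$, and $Y'$ to be the set of letters with $|\wt\pi|_a=|\wt\pi|_b=0$. The corresponding $A$-module is $J/(y)$, and the letters of $Y\setminus Y'$ have degree $\delta-1$. It follows that
\begin{equation}\label{lower}
\Tor_j^A(J/(y),k)\text{ lives in degrees at most }(j+1)\delta-1.
\end{equation}

Let $F$ be the minimal resolution of $A/I$. The $c$ elements of $y$ have degree $\delta$. By Proposition~\ref{generic} and Lemma~\ref{link}.(\ref{link.a}), the complex $F^*(-c\delta)$ is the minimal resolution of $J/(y)$. A basis element of $F_i$ of degree $g$ gives a basis element of this resolution in position $c-i$ and degree $c\delta-g$. By (\ref{lower}),
$$c\delta-g\le(c-i+1)\delta-1.$$
Thus $g>(i-1)\delta$; and $g\le i\delta$ by (\ref{upper}).
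\end{proof}

\section{The proof of Theorem~\ref{model}.}\label{s-proof}

\begin{proof}
Choose $N$, a route to some $\mu$, and $\tau_1,\dots,\tau_\ell\in\m$ as in Proposition~\ref{spec}. Let $A=\Lambda[t_1,\dots,t_\ell]$, graded as in Section~\ref{s-deg}, and let $\delta=|\mu|_b$. If $\delta$ were zero, then the coordinate of weight $\mu$, which is $\pm1$, would belong to $I$. So $\delta$ is positive.

The part of $A$ of multidegree zero is the local ring $\Lambda$, and the multidegrees of the variables are positive roots. Hence $A/I(v(t))$ has a minimal multigraded free resolution $F$. The entries of its differentials lie in the ideal $\mathfrak n$ generated by the variables and the maximal ideal of $\Lambda$. By Proposition~\ref{generic}, $F$ has length at most $c$, and $y(v(t))$ is weakly regular in both $A$ and $k[t_1,\dots,t_\ell]$.

Apply Lemma~\ref{link}.(\ref{link.b}) to $A\to k[t_1,\dots,t_\ell]$. We see that $F\otimes_\Lambda k$ is the minimal resolution of Proposition~\ref{bounds}. Therefore $F$ is $\delta$-narrow.

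Now apply Lemma~\ref{link}.(\ref{link.b}) to the map $A\to P$ with $t_j\mapsto\tau_j$. The sequence $y(v(\tau))$ is regular, so $F\otimes_AP$ resolves $P/I(v(\tau))=P/I$. This resolution is minimal because $\mathfrak n$ is sent into $\m$. This completes the proof of Theorem~\ref{model}, and with it the proof of Theorem~\ref{main}.
\end{proof}

\section{Matrix factorizations and Koszul homology.}\label{s-app}

In general, one needs a whole system of higher homotopies to pass from a resolution over $P$ to a resolution over a hypersurface ring. For a licci ideal, one homotopy on the minimal resolution is enough.

\begin{corollary}\label{MF}
Adopt Data~{\rm\ref{data}}, and let $(F,d)$ be the minimal free resolution of $P/I$, with the product of Theorem~{\rm\ref{main}}. Let $f\in I$ be a regular element of $P$, let $\Pbar=P/(f)$, and choose $e\in F_1$ with $d(e)=f$. Write $e$ also for left multiplication by $e$. Then the maps
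$$F_{\rm even}\xrightarrow{\ d+e\ }F_{\rm odd}\xrightarrow{\ d+e\ }F_{\rm even}$$
form a matrix factorization of $f$. The modules $L_n=\bigoplus_{j\ge0}T^{(j)}F_{n-2j}\otimes_P\Pbar$, with the differential
$$T^{(j)}x\mapsto T^{(j)}d(x)+T^{(j-1)}ex,$$
form a resolution of $P/I$ by free $\Pbar$-modules. From position $c$ onward, this resolution is given by the matrix factorization.
\end{corollary}

\begin{proof}
The Leibniz rule gives $de+ed=f$, and associativity gives $e(ex)=e^2x=0$. Hence $(d+e)^2=f$, and $d,e,0,0,\dots$ is a system of higher homotopies for $f$. The complex $L$ is the resolution which \cite[Thm.~7.2]{Ei80} attaches to this system. The last assertion holds because $F$ has length $c$.
\end{proof}

\begin{chunk}
Let $\mfK$ be generated by a regular sequence of any length $c$, and let $f\in\m$ be a regular element. Corollary~\ref{MF} resolves $\Pbar/\mfK\Pbar$ whenever $\mfK:f$ is licci and $\mfK:(\mfK:f)=(\mfK,f)$. The second condition is automatic if $P$ is Gorenstein of dimension $c$. This extends the conclusion of \cite{Ku19} to every grade under a licci hypothesis. It does not contain the result of \cite{Ku19}, because a Gorenstein ideal of grade four need not be licci.
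\end{chunk}

\begin{corollary}
Let $P$ be a regular local ring and $I\subseteq\m^2$ be a licci ideal. The Koszul complex on a minimal generating set of the maximal ideal of $P/I$ is connected to its homology algebra $\Tor^P(P/I,k)$ by quasi-isomorphisms of $\DG$-algebras.
\end{corollary}

\begin{proof}
Let $K$ be the Koszul complex which resolves $k$ over $P$, and let $F$ be the $\DG$-algebra of Theorem~\ref{main}. The maps
$$K\otimes_PP/I\longleftarrow K\otimes_PF\longrightarrow k\otimes_PF$$
are quasi-isomorphisms of $\DG$-algebras. The differential of $k\otimes_PF$ is zero because $F$ is minimal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Av81} L.~Avramov, \emph{Obstructions to the existence of multiplicative structures on minimal free resolutions}, Amer. J. Math. \textbf{103} (1981), 1--31.

\bibitem{AKM} L.~Avramov, A.~Kustin, and M.~Miller, \emph{Poincar\'e series of modules over local rings of small embedding codepth or small linking number}, J. Algebra \textbf{118} (1988), 162--204.

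\bibitem{BW16} H.~Bao and W.~Wang, \emph{Canonical bases in tensor products revisited}, Amer. J. Math. \textbf{138} (2016), 1731--1738; arXiv:1403.0039.

\bibitem{BE77} D.~Buchsbaum and D.~Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension $3$}, Amer. J. Math. \textbf{99} (1977), 447--485.

\bibitem{Ei80} D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980), 35--64.

\bibitem{GMMP} H.~Geller, D.~Martin, M.~Mastroeni, and H.~Potts-Rubin, \emph{DG algebra structures on mapping cones with an application to edge ideals}, arXiv:2609.34020.

\bibitem{GNW1} L.~Guerrieri, X.~Ni, and J.~Weyman, \emph{The linkage class of a grade three complete intersection}, arXiv:2412.00399.

\bibitem{GNW2} L.~Guerrieri, X.~Ni, and J.~Weyman, \emph{Generic models of licci ideals parametrized by Schur functors}, arXiv:2506.09598.

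\bibitem{HU87} C.~Huneke and B.~Ulrich, \emph{The structure of linkage}, Ann. of Math. (2) \textbf{126} (1987), 277--334.

\bibitem{Ka93} M.~Kashiwara, \emph{The crystal base and Littelmann's refined Demazure character formula}, Duke Math. J. \textbf{71} (1993), 839--858.

\bibitem{Ka96} M.~Kashiwara, \emph{Similarity of crystal bases}, Contemp. Math. \textbf{194} (1996), 177--186.

\bibitem{Ku87} A.~Kustin, \emph{Gorenstein algebras of codimension four and characteristic two}, Comm. Algebra \textbf{15} (1987), 2417--2429.

\bibitem{Ku94} A.~Kustin, \emph{The minimal resolution of a codimension four almost complete intersection is a DG-algebra}, J. Algebra \textbf{168} (1994), 371--399.

\bibitem{Ku19} A.~Kustin, \emph{Use DG-methods to build a matrix factorization}, arXiv preprint, 2019.

\bibitem{KM80} A.~Kustin and M.~Miller, \emph{Algebra structures on minimal resolutions of Gorenstein rings of embedding codimension four}, Math. Z. \textbf{173} (1980), 171--184.

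\bibitem{KM83} A.~Kustin and M.~Miller, \emph{Multiplicative structure on resolutions of algebras defined by Herzog ideals}, J. London Math. Soc. (2) \textbf{28} (1983), 247--260.

\bibitem{LLM} V.~Lakshmibai, P.~Littelmann, and P.~Magyar, \emph{Standard monomial theory and applications}, in Representation Theories and Algebraic Geometry, Kluwer, 1998, 319--364.

\bibitem{Li94} P.~Littelmann, \emph{A Littlewood--Richardson rule for symmetrizable Kac--Moody algebras}, Invent. Math. \textbf{116} (1994), 329--346.

\bibitem{Li98} P.~Littelmann, \emph{Contracting modules and standard monomial theory for symmetrizable Kac--Moody algebras}, J. Amer. Math. Soc. \textbf{11} (1998), 551--567.

\bibitem{Ma18} T.~Marquis, \emph{An introduction to Kac--Moody groups over fields}, European Mathematical Society, Z\"urich, 2018.

\bibitem{Pa93} S.~Palmer, \emph{Algebra structures on resolutions of rings defined by grade four almost complete intersections}, J. Algebra \textbf{159} (1993), 1--46.

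\bibitem{PS74} C.~Peskine and L.~Szpiro, \emph{Liaison des vari\'et\'es alg\'ebriques. I}, Invent. Math. \textbf{26} (1974), 271--302.

\bibitem{Pr70} S.~Priddy, \emph{Koszul resolutions}, Trans. Amer. Math. Soc. \textbf{152} (1970), 39--60.

\bibitem{Ro16} G.~Rousseau, \emph{Groupes de Kac--Moody d\'eploy\'es sur un corps local, II. Masures ordonn\'ees}, Bull. Soc. Math. France \textbf{144} (2016), 613--692.

\bibitem{Sr91} H.~Srinivasan, \emph{Minimal algebra resolutions for cyclic modules defined by Huneke--Ulrich ideals}, J. Algebra \textbf{137} (1991), 433--472.

\bibitem{Sr96} H.~Srinivasan, \emph{A grade five Gorenstein algebra with no minimal algebra resolutions}, J. Algebra \textbf{179} (1996), 362--379.

\end{thebibliography}

\end{document}
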